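# Stark's conjecture and Hilbert's twelfth problem for complex cubic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Bergeron, Charollois and García: the smoothed values of the elliptic gamma function attached to a complex cubic field $K$ are units in ray class fields of $K$ and satisfy an explicit reciprocity law. We deduce the integral rank one abelian Stark conjecture over $K$, including its abelian condition, and show that these values generate $K^{\mathrm{ab}}$. The proof uses the pseudodivisors of Felder, Henriques, Rossi and Zhu, with a unit of $K$ in the role of Frobenius.

## 1. Introduction

### 1.1. Results

Let $K\subset\mathbb C$ be a non-real cubic field, with ring of integers $\mathcal O$ and real embedding $\rho$. For a nonzero ideal $\mathfrak f$, let $K(\mathfrak f)\subset\mathbb C$ be the narrow ray class field, with Artin symbols $\sigma_{\mathfrak b}$. The units $\varepsilon\equiv1\bmod\mathfrak f$ with $\rho(\varepsilon)>0$ form an infinite cyclic group. Let $\varepsilon_{\mathfrak f}$ be its generator with $\rho(\varepsilon_{\mathfrak f})<1$. Put $\mathbf e(z)=e^{2\pi iz}$.

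We recall the construction of [BCG, §2.2]. Suppose that $K(\mathfrak f)$ is totally complex. Let $L=\mathfrak f\mathfrak b^{-1}$ with $\mathfrak b$ integral and prime to $\mathfrak f$. Let $\mathfrak a$ be an ideal of prime norm, prime to $6\mathrm N\mathfrak f$. An *admissible* element $h\in1+L$ determines a primitive vector $\gamma\in L\cap\mathbb Qh$ and a surjective linear form $a:L\to\mathbb Z$ such that
$$\mathfrak a^{-1}L=L+\mathbb Z\gamma/\mathrm N\mathfrak a,\qquad a(\gamma)=b(\gamma)=0,\qquad b(x):=a(\varepsilon_{\mathfrak f}^{-1}x).\tag{1.1}$$
The signs of $a$ and $\gamma$ are fixed by orientation conventions. The elliptic gamma function of [FHRZ, §3] is the convergent product
$$\Gamma_{a,b}(z;L)=\frac{\prod_{a(\delta)>0\ge b(\delta)}\bigl(1-\mathbf e((z-\delta)/\gamma)\bigr)}{\prod_{a(\delta)\le0<b(\delta)}\bigl(1-\mathbf e((\delta-z)/\gamma)\bigr)},\qquad\delta\in L/\mathbb Z\gamma .$$
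Using $\gamma/\mathrm N\mathfrak a$ in place of $\gamma$ for the lattice $\mathfrak a^{-1}L$, set
$$\mathbf\Gamma_{\mathfrak a,h}(L)=\Gamma_{a,b}(h;\mathfrak a^{-1}L)\big/\Gamma_{a,b}(h;L)^{\mathrm N\mathfrak a}.$$

**Theorem A** (the conjecture of [BCG, §2.3]). *The number $\mathbf\Gamma_{\mathfrak a}(L)=\mathbf\Gamma_{\mathfrak a,h}(L)$ is independent of $h$ and is a unit of $K(\mathfrak f)$. It has absolute value $1$ at every place above the real place of $K$. For every integral ideal $\mathfrak c$ prime to $\mathfrak f$,*
$$\sigma_{\mathfrak c}\,\mathbf\Gamma_{\mathfrak a}(L)=\mathbf\Gamma_{\mathfrak a}(\mathfrak c^{-1}L).$$

**Theorem B** (Stark's conjecture [St] over $K$). *Let $H\subset\mathbb C$ be a finite abelian extension of $K$ containing exactly $W$ roots of unity. Let $S$ be a finite set of at least three places of $K$, containing the archimedean and the ramified places. There is a unit $u$ of $H$ such that:*

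1. *$\zeta_S'(0,\sigma)=-\frac1W\log|\sigma u|^2$ for all $\sigma\in\mathrm{Gal}(H/K)$;*
2. *$u$ has absolute value $1$ at every place above the real place of $K$;*
3. *$H(u^{1/W})$ is abelian over $K$.*

In every other case of the rank one abelian conjecture [T, IV.2.2] over $K$, two places of $S$ split completely. The conjecture is known in that situation [T, IV.3].

**Corollary C.** *The numbers $\mathbf\Gamma_{\mathfrak a}(\mathfrak f\mathfrak b^{-1})$ generate the maximal abelian extension of $K$.*

### 1.2. Previous results

Stark proved his conjecture over $\mathbb Q$ and over imaginary quadratic fields [St]. Over general base fields it is known in special situations, such as quadratic extensions [T, IV.5].

For real quadratic fields, Radchenko and Wheeler recently proved that the conjectural Stark units are algebraic [RW]. As reported in [Z, §1], they then obtained assertions 1 and 2 for those fields, after an independent researcher had communicated further results. I have not seen that later work, and its methods may overlap with §§5–6 below.

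For complex cubic fields the following was known.

* Bergeron, Charollois and García proved the Kronecker limit formula [BCG, Theorem 3.2]
$$\log|\mathbf\Gamma_{\mathfrak a,h}(\mathfrak f\mathfrak b^{-1})|^2=\zeta'_{\mathfrak f}(\mathfrak a\mathfrak b,0)-\mathrm N\mathfrak a\;\zeta'_{\mathfrak f}(\mathfrak b,0),\tag{1.2}$$
where $\zeta_{\mathfrak f}(\mathfrak b,s)$ is the partial zeta function of the narrow ray class of $\mathfrak b$.
* Independence of $h$ was proved in [C] and [Z].
* Zhang [Z] proved Theorem B when $H\subset K\mathbb Q^{\mathrm{ab}}$ and $S$ contains all places above the primes ramified in $H/\mathbb Q$. Under similar hypotheses he showed that $|\mathbf\Gamma_{\mathfrak a,h}(L)|$ is the absolute value of a unit.

Even the algebraicity of $\mathbf\Gamma_{\mathfrak a,h}(L)$ was open in general, though supported by extensive computation [BCG, M]. The new results are Theorem A (apart from independence of $h$), Theorem B for arbitrary $H$ and $S$, and Corollary C. Formula (1.2) is used only in §7.

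### 1.3. Method

The idea taken from [FHRZ, §5] is that "half of an orbit" of a rank three subgroup $L\subset\mathbb C$ behaves like a divisor. Two such halves differ by a true divisor, and the elliptic gamma function is a function with that divisor. We use this idea to build cocycles of $L\rtimes\langle\eta\rangle$, where $\eta$ is a unit, and we evaluate them at fixed points (§§2–3). A residue computation gives a quadratic identity between the values for $\eta$ and for $\eta^2$ (§4). Reducing it at a prime dividing $\eta-1$ gives a Frobenius congruence (§5), from which the theorems follow.

Extracting finite identities from residues is modelled on [RW] and [GRW]. The identity of §4 is a finite analogue of the inversion formula of [SW]. The normalization in §3 follows Kato's construction of Siegel units [K, §1]. Passing from congruences to reciprocity is the classical argument of complex multiplication.

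## 2. Factors and their values

Let $L$ be a fractional ideal. Put $X=X_L=K/L$, and write $X[\beta]$ for the kernel of $\beta\in\mathcal O$. Put $\varepsilon_0=\varepsilon_{\mathcal O}$. The letters $\eta,\theta$ always denote positive powers of $\varepsilon_0$. Thus $0<\rho(\eta)<1$ and $\mathbb Q(\eta)=K$. Let
$$\mathcal G(L,\eta)=\{z\mapsto\eta^jz+\lambda:\ j\in\mathbb Z,\ \lambda\in L\}.$$
We identify $\lambda\in L$ with the translation by $\lambda$, and $\eta$ with $z\mapsto\eta z$.

### 2.1. Definitions

Let $D:X\to\mathbb Z$ have finite support. A *pseudodivisor of type $D$* is a function $P:K\to\mathbb Z$, supported on finitely many cosets of $L$, such that on every bounded subset of $\mathbb C$
$$P(x)=0\ \text{ for }\rho(x)\ll0,\qquad P(x)=D(x)\ \text{ for }\rho(x)\gg0.$$
Since $L$ is a lattice in $\mathbb C\times\mathbb R$, a pseudodivisor has type $0$ exactly when it is a locally finite divisor on $\mathbb C$. An $L$-invariant pseudodivisor is zero.

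A *factor* of level $(L,\eta)$ and type $D$ is a family of nonzero meromorphic functions $c_g$ on $\mathbb C$, for $g\in\mathcal G(L,\eta)$, such that
$$c_{gg'}(z)=c_g(g'z)\,c_{g'}(z),\qquad\operatorname{div}c_g=P\circ g-P$$
for some pseudodivisor $P$ of type $D$. The factor determines $P$. An *$L$-factor* is defined in the same way, using translations only. Factors form a group under multiplication. We call $c$ *equivalent* to $(c_g\cdot\varphi\circ g/\varphi)_g$ whenever $\varphi$ is meromorphic with divisor supported on finitely many cosets of $L$ in $K$.

Let $\theta$ be a power of $\eta$, and let $x\in K$ satisfy $(\theta-1)x\in L$. The map $g(z)=x+\theta(z-x)$ lies in $\mathcal G(L,\eta)$, and $c_g$ has order $0$ at $x$. Define the *value*
$$F(x,\theta)=\theta^{-P(x)}c_g(x)\in\mathbb C^\times.$$
The function $\varphi\circ g/\varphi$ takes the value $\theta^{\operatorname{ord}_x\varphi}$ at $x$, so equivalent factors have the same values. For $k\in\mathcal G(L,\eta)$, let $z\to x$ in $c_{kgk^{-1}}(kz)c_k(z)=c_k(gz)c_g(z)$. This gives $F(kx,\theta)=F(x,\theta)$. Hence $F(\cdot,\theta)$ is an $\eta$-invariant function on $X[\theta-1]$. On that group $F(x,\theta^j)=F(x,\theta)^j$.

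### 2.2. Operations

*Restriction.* A factor restricts to smaller lattices and to powers of $\eta$, with the same values.

*Pull-back.* Let $j(z)=\beta z+t$ with $\beta\in K^\times$ and $(\eta-1)t\in L$. Then $(j^*c)_g=c_{jgj^{-1}}\circ j$ is a factor of level $(\beta^{-1}L,\eta)$. If $\rho(\beta)>0$, it has type $D\circ j$ and values $F(jx,\theta)$. If $\rho(\beta)<0$, its pseudodivisor is $(P-D)\circ j$, so it has type $-D\circ j$ and values $\theta^{D(jx)}F(jx,\theta)$.

*Norm.* Let $L\subset L'$, and let $R$ represent $L'/L$. For $g\in\mathcal G(L',\eta)$ and $r\in R$, there is a unique $r^g\in R$ such that $g_r(z)=g(z-r)+r^g$ lies in $\mathcal G(L,\eta)$. Put
$$c'_g(z)=\prod_{r\in R}c_{g_r}(z+r).$$
This is the usual corestriction of cocycles. Up to equivalence it is independent of $R$ and transitive in $L'$. Its pseudodivisor is $\sum_rP(\cdot+r)$, so its type is the push-forward of $D$ to $X_{L'}$. Its values are
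$$F'(x,\theta)=\prod_{o}F(x_o,\theta^{|o|}),\tag{2.1}$$
where $o$ runs over the $\theta$-orbits in $(x+L')/L$ and $x_o\in o$.

To check (2.1), take $g$ fixing $x$ with linear part $\theta$. An orbit corresponds to a cycle $r_0,\dots,r_l=r_0$ of $r\mapsto r^g$. Put $P_i=P(x+r_i)$. Evaluate $c$ at the composite $g_{r_{l-1}}\cdots g_{r_0}$ and the point $x+r_0$. By the cocycle rule, the result is $\lim_{z\to x}\prod_ic_{g_{r_i}}(z+r_i)$ times $\theta$ to the power
$$\sum_{i=0}^{l-1}i(P_{i+1}-P_i)=lP_0-\sum_{i=0}^{l-1}P_i.$$
This is exactly what (2.1) requires.

### 2.3. Classification

A surjection $\nu:L\to\mathbb Z$ has the form $x\mapsto\mathrm{Tr}(\beta x)$. So on $K$ we have $\nu=\nu_0\rho+\ell$, with $\nu_0\in\mathbb R^\times$ and $\ell:\mathbb C\to\mathbb R$ a nonzero real linear form. Call $\nu$ *positive* if $\nu_0>0$. Fix a positive $\nu$, put $\Lambda=\ker\nu$, and choose $\alpha\in L$ with $\nu(\alpha)=1$. Since $K\cap\mathbb R=\mathbb Q$, the group $\Lambda$ is a lattice in $\mathbb C$.

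**Lemma 2.1.** *Let $\psi$ be a $\Lambda$-elliptic function with zeros and poles in $K$, and let $D$ be the image in $X$ of its divisor on $\mathbb C/\Lambda$. Let $(\psi_\lambda)_{\lambda\in L}$ be the cocycle with $\psi_\alpha=\psi$ and $\psi_\lambda=1$ for $\lambda\in\Lambda$. It is an $L$-factor of type $D$. Every $L$-factor of type $D$ is equivalent to $(\kappa(\lambda)\psi_\lambda)$ for some homomorphism $\kappa:L\to\mathbb C^\times$.*

*Proof.* For the first claim take $P(x)=\sum_{m\ge1}\operatorname{ord}_{x-m\alpha}\psi$.

For the second we may assume $\psi=1$; compare [FHRZ, §6]. By Weierstrass's theorem we may assume that all $c_\lambda$ are entire without zeros. Then $c|_\Lambda$ defines a line bundle on $\mathbb C/\Lambda$, and $c_\alpha$ identifies this bundle with its translate by the non-torsion point $\alpha$. The bundle therefore has degree $0$, and after an equivalence $c_\lambda$ is constant for $\lambda\in\Lambda$. Now $c_\alpha$ is entire and $\Lambda$-periodic, hence constant. ∎

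Call $D$ *balanced* if $\sum D(x)=0$ and $\sum D(x)x=0$ in $X$.

**Proposition 2.2.**

*(a) A factor of type $0$ is equivalent to a unique homomorphism $\kappa:\mathcal G(L,\eta)\to\mathbb C^\times$. Its values are $\kappa(\theta)\kappa((1-\theta)x)$, and $\kappa|_L$ factors through the finite group $L/(\eta-1)L$. In particular, $F(\cdot,\eta)$ is a constant times a character of $X[\eta-1]$.*

*(b) Every balanced $\eta$-invariant $D$ is the type of a factor of level $(L,\eta)$.*

*Proof.* (a) By Lemma 2.1 we may assume that $c|_L$ is constant. Then the cocycle at $z\mapsto\eta z$ is entire without zeros and has $L$-periodic logarithmic derivative. So it equals $Ae^{Bz}$, and the equivalence given by $e^{Bz/(1-\eta)}$ makes it constant. The formula for the values is immediate, and the values determine $\kappa$.

(b) Lift $D$ to a principal divisor on $\mathbb C/\Lambda$. Lemma 2.1 gives an $L$-factor $c$ of type $D$. The $L$-factor $c_{\eta\lambda}(\eta z)$ has the same type, so
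$$c_{\eta\lambda}(\eta z)\Phi(z)=\kappa(\lambda)\,\Phi(z+\lambda)c_\lambda(z)$$
for some meromorphic $\Phi$ and some homomorphism $\kappa$. Since $\eta-1$ is injective on $L$ and $\mathbb C^\times$ is divisible, we can multiply $c$ by a homomorphism $L\to\mathbb C^\times$ to arrange $\kappa=1$. Assigning $\Phi$ to $z\mapsto\eta z$ then extends $c$ to the semidirect product. Finally, $\operatorname{div}\Phi-(P\circ\eta-P)$ is an $L$-invariant pseudodivisor, hence zero. ∎

## 3. The canonical factor

For $m\ge1$, let $N_m$ be the norm from $L$ to $m^{-1}L$ followed by pull-back along $z\mapsto z/m$. These operators commute on equivalence classes of level $(L,\eta)$. On types, $N_m$ is push-forward by multiplication by $m$.

For an integral ideal $\mathfrak a$ prime to $6$, put
$$D_{\mathfrak a}=\sum_{t\in\mathfrak a^{-1}L/L}[t]-\mathrm N\mathfrak a\,[0].$$
It is balanced and is fixed by $\eta$, $N_2$ and $N_3$.

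**Proposition 3.1.** *There is a unique class $\Theta_{\mathfrak a}$ of factors of level $(L,\eta)$ and type $D_{\mathfrak a}$ fixed by $N_2$ and $N_3$.*

*Proof.* By Proposition 2.2(a), the classes of type $0$ form the group $\mathbb C^\times\times\mathrm{Hom}(L/(\eta-1)L,\mathbb C^\times)$. The definition of the norm shows that $N_m$ acts on the two components by the exponents $m^3$ and $m^2$. (For the first, use that the elements of $m^{-1}L/L$ sum to zero.) We have $\gcd(7,26)=\gcd(3,8)=1$. So, writing additively, there are endomorphisms $U,V$ of this group, given by integers on each component, with $U(N_2-1)+V(N_3-1)=1$. This proves uniqueness. If $c$ is any class of type $D_{\mathfrak a}$, then $c-U(N_2-1)c-V(N_3-1)c$ is fixed by $N_2$ and $N_3$. ∎

By uniqueness, these classes are compatible with restriction to powers of $\eta$. Denote their values by $E_{\mathfrak a}(x,\eta;L)$.

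**Proposition 3.2.**

*(a) $E_{\mathfrak a}(\beta x,\eta;\beta L)=E_{\mathfrak a}(x,\eta;L)$ if $\rho(\beta)>0$.*

*(b) $E_{\mathfrak a}(-x,\eta;L)=E_{\mathfrak a}(x,\eta;L)^{-1}$ if $x\notin\mathfrak a^{-1}L$.*

*(c) If $\mathfrak c$ is integral and prime to $\mathfrak a$, then $E_{\mathfrak a}(x,\eta;\mathfrak c^{-1}L)=\prod_oE_{\mathfrak a}(x_o,\eta^{|o|};L)$, where $o$ runs over the $\eta$-orbits in $(x+\mathfrak c^{-1}L)/L$.*

*(d) If $\mathfrak a'$ is integral and prime to $6$, then $E_{\mathfrak a\mathfrak a'}(x,\eta;L)=E_{\mathfrak a}(x,\eta;\mathfrak a'^{-1}L)\,E_{\mathfrak a'}(x,\eta;L)^{\mathrm N\mathfrak a}$.*

*Proof.* Linear pull-backs and norms commute with $N_2$ and $N_3$. So does restriction from $\mathfrak a'^{-1}L$ to $L$, because the same representatives $R$ serve for both lattices. Each identity therefore compares two classes of the same type fixed by $N_2$ and $N_3$. Apply Proposition 3.1 and §2.2. ∎

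**Proposition 3.3.** *In the setting of §1.1, $\mathbf\Gamma_{\mathfrak a,h}(L)=E_{\mathfrak a}(1,\varepsilon_{\mathfrak f};L)^{\pm1}$, with a sign independent of $\mathfrak a$, $\mathfrak f$, $L$ and $h$.*

*Proof.* Write $N=\mathrm N\mathfrak a$ and $\varepsilon=\varepsilon_{\mathfrak f}$. The function
$$\phi(z)=\frac{1-\mathbf e(Nz/\gamma)}{(1-\mathbf e(z/\gamma))^N}$$
is even and tends to $1$ exponentially as $\operatorname{Im}(z/\gamma)\to\pm\infty$. For $m=2,3$ it satisfies
$$\prod_{j\bmod m}\phi(z+j\gamma/m)=\phi(mz).\tag{3.1}$$
Let $I(x)=1$ if $a(x)>0$, and $I(x)=0$ otherwise. For $g\in\mathcal G(L,\varepsilon)$ with linear part $1$ or $\varepsilon^{-1}$, put
$$c_g(z)=\prod_{\delta\in L/\mathbb Z\gamma}\phi(z-\delta)^{I(g\delta)-I(\delta)}.\tag{3.2}$$
For $g_0(z)=\varepsilon^{-1}z$, (1.1) gives $c_{g_0}(z)^{-1}=\Gamma_{a,b}(z;\mathfrak a^{-1}L)/\Gamma_{a,b}(z;L)^N$. Every other product (3.2) differs from $1$ or from $c_{g_0}$ by finitely many translates of the elliptic functions
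$$\psi^a(z)=\prod_{\delta\in(L\cap\ker a)/\mathbb Z\gamma}\phi(z-\delta),\qquad\psi^b(z)=\prod_{\delta\in(L\cap\ker b)/\mathbb Z\gamma}\phi(z-\delta).$$

The functions $\psi^a(\varepsilon^{-1}z)$ and $\psi^b(z)$ have the same divisor on $\mathbb C/(L\cap\ker b)$. By (3.1), both satisfy $\prod_{mz'=z}\psi(z')=\psi(z)$ on this curve for $m=2,3$. Their ratio is thus a constant $\kappa$ with $\kappa^3=\kappa^8=1$, so they are equal. Hence $c_{\lambda\circ g_0}(z)=c_\lambda(g_0z)c_{g_0}(z)$. Reindexing (3.2) gives $c_{g\circ\lambda}(z)=c_g(z+\lambda)c_\lambda(z)$. So (3.2) extends to a cocycle on $\mathcal G(L,\varepsilon)$.

This cocycle is a factor. If $a$ is positive, its pseudodivisor is $ID_{\mathfrak a}$, of type $D_{\mathfrak a}$. If $-a$ is positive, it is $(I-1)D_{\mathfrak a}$, of type $-D_{\mathfrak a}$. The orientation convention of [BCG] prescribes the sign of $a$ on the factor $\mathbb R$ of $K\otimes\mathbb R=\mathbb R\times\mathbb C$, so the same alternative always occurs.

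Compute the norm to $m^{-1}L$, for $m=2,3$, using representatives with $0\le a(r)<1$. Then $I(\delta-r)=I(\delta)$ for $\delta\in L$. So the norm is given by (3.2) with $\delta$ running over $m^{-1}L/\mathbb Z\gamma$, and (3.1) shows that $N_mc=c$. Therefore $c$ represents $\Theta_{\mathfrak a}^{\pm1}$.

Finally, let $g(z)=h+\varepsilon^{-1}(z-h)$. Since $a(h)=b(h)=0$, we have $c_g=c_{g_0}$. Also $h\notin\mathfrak a^{-1}L$ and $h\equiv1\bmod L$. Hence $F(1,\varepsilon)=c_g(h)^{-1}=\mathbf\Gamma_{\mathfrak a,h}(L)$. ∎

## 4. A quadratic identity

Call a type *quadratic* if it has the form $[x_1]+[x_2]-[x_3]-[x_4]$ with $x_1+x_2=x_3+x_4$. The points need not be distinct.

**Theorem 4.1.** *Let $c$ be a factor of level $(L,\eta)$ and quadratic type. Let $G=X[\eta-1]$ and $s\in G$. There are integers $e(x)$ such that*
$$\Sigma=\sum_{x\in G}\eta^{e(x)}F(x,\eta)F(s-x,\eta)$$
*satisfies one of the following.*

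*(i) $\Sigma$ is zero, or is $|G|$ times one of its terms.*

*(ii) For suitable signs and integers $e'(z)$,*
$$\Sigma=\frac{\eta-1}{\eta+1}\sum_{z\in X,\ z+\eta z=s}\pm\eta^{e'(z)}F(z,\eta^2).$$

Note that $z+\eta z=s$ implies $z\in X[\eta^2-1]$.

*Proof.* Fix $\nu,\Lambda,\alpha$ as in §2.3. Let $\vartheta$ be the Weierstrass sigma function of $\Lambda$. We write $\mathbf 1[\cdot]$ for the indicator of a condition.

**Step 1: normal form.** Lift $s$ and the $x_i$ to $K$, with $x_1+x_2=x_3+x_4$. Put $\iota(z)=s-z$ and $C=c\cdot\iota^*c$. Up to a power of $\eta$, the value of $C$ at $(x,\eta)$ is $F(x,\eta)F(s-x,\eta)$. Put
$$t_1=\tfrac s2-x_1-\alpha,\quad t_2=\tfrac s2-x_2,\quad t_3=x_3-\tfrac s2+\alpha,\quad t_4=x_4-\tfrac s2+\alpha,$$
so that $\sum t_i=\alpha$. From now on we use the coordinate $u=z-s/2$ for $C$ and for the action of $\mathcal G(L,\eta)$. In this coordinate $C$ has type $\sum_i([-t_i]-[t_i])$.

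If this type is zero, Proposition 2.2(a) gives (i). Assume it is not zero. Then $t_i+t_j\notin L$ for $i\ne j$, and some $2t_i\notin L$. By changing the lifts we can therefore arrange, while keeping $\sum t_i=\alpha$, that
$$\nu(2t_i)\in\{0,1\}\quad\text{whenever }2t_i\in L.\tag{4.1}$$

By Lemma 2.1 we may assume that $c_\lambda=\kappa(\lambda)\psi_\lambda$, with
$$\psi(z)=\frac{\vartheta(z-x_1)\vartheta(z-x_2)}{\vartheta(z-x_3)\vartheta(z-x_4)}.$$
Put $Q(u)=\prod_i\vartheta(u+t_i)$ and $w(u)=\vartheta(t_1+u)\vartheta(t_1-u)$. The homomorphism $\kappa$ cancels in $C$. Thus $C_\lambda=1$ for $\lambda\in\Lambda$, and
$$C_\alpha(u)=\frac{\psi(s/2+u)}{\psi(s/2-u-\alpha)}=\frac{Q(u)}{Q(-u-\alpha)}\cdot\frac{w(u+\alpha)}{w(u)}.$$
The equivalent factor $\tilde C_g=C_g\cdot w/(w\circ g)$ has $\tilde C_\alpha(u)=Q(u)/Q(-u-\alpha)$. Its pseudodivisor is therefore
$$P(u)=\sum_i\Bigl(\mathbf 1[u+t_i\in L,\ \nu(u+t_i)\ge1]-\mathbf 1[u-t_i\in L,\ \nu(u-t_i)\ge0]\Bigr).\tag{4.2}$$

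**Step 2: a telescoping identity.** Let $\tilde Z$ be the disjoint union of the lines $\{(u,v):u=gv\}$, where $g\in\mathcal G(L,\eta)$ has linear part $\eta$. The group $L^2$ acts on $\tilde Z$ by translations. Let $T$ and $T'$ be the translations by $(\alpha,0)$ and $(0,\alpha)$. Define $\Phi(gv,v)=\tilde C_g(v)$. This function has order $P(u)-P(v)$ at $(u,v)$, and
$$\Phi\circ T=\frac{Q(u)}{Q(-u-\alpha)}\Phi,\qquad\Phi\circ T'=\frac{Q(-v-\alpha)}{Q(v)}\Phi .$$
Set
$$A=\frac{\vartheta(2v+\alpha)\,Q(-u)}{Q(v)\,\vartheta(u+v)\vartheta(u-v-\alpha)}\,\Phi,\qquad B=\frac{\vartheta(2u)}{\vartheta(u+v)\vartheta(u-v)}\,\Phi .$$

Since $\sum t_i=\alpha$, the function
$$\xi\longmapsto\frac{Q(\xi)}{\vartheta(\xi-u)\vartheta(\xi+u)\vartheta(\xi-v)\vartheta(\xi+v+\alpha)}$$
is elliptic. Multiply its residues at $u,-u,-v-\alpha,v$ by $\vartheta(2u)\vartheta(2v+\alpha)\Phi/Q(v)$. The results are $A\circ T$, $-A$, $B\circ T'$ and $-B$. Hence
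$$A\circ T-A+B\circ T'-B=0.\tag{4.3}$$

The function $\Phi\,w(u)/w(v)=C_g(v)$ is $\Lambda^2$-invariant. By the quasi-periodicity of $\vartheta$, both $\vartheta(2u)w(v)/\bigl(w(u)\vartheta(u+v)\vartheta(u-v)\bigr)$ and $A/B$ are elliptic in each of $u$ and $v$. So $A$ and $B$ are meromorphic functions on $Z=\tilde Z/\Lambda^2$.

**Step 3: the residue theorem.** Since $\eta$ has degree $3$, the group $\Lambda+\eta\Lambda$ has finite index in $L$, and $\Lambda\cap\eta\Lambda$ has rank one. Thus $Z$ is a finite union of cylinders. Put $r=\rho(\eta)\in(0,1)$ and
$$Y(u,v)=\ell(u)-r\ell(v)+\nu_0\,\rho(u-\eta v).$$
Here $u-\eta v\in K$ is constant on each line. Translation by $(\lambda,\lambda')$ adds $\nu(\lambda)-r\nu(\lambda')$ to $Y$. So $Y$ is defined on $Z$, with $Y\circ T=Y+1$ and $Y\circ T'=Y-r$. On each line $Y$ is real affine, with nonzero linear part $\ell((\eta-r)v)$. Hence $Y:Z\to\mathbb R$ is proper. All poles of $A$ and $B$ have coordinates in $K$, and at such points $Y=\nu(u)-r\nu(v)$.

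Write $\operatorname{Res}A$ and $\operatorname{Res}B$ for the residues of $A\,dv$ and $B\,dv$. For an orbit $o$ of $\langle T,T'\rangle$ in $Z$ and generic real $y$, put
$$J_o(y)=\sum_{\substack{q\in o\\ y<Y(q)<y+1}}\operatorname{Res}_qA\ -\sum_{\substack{q\in o\\ y-r<Y(q)<y}}\operatorname{Res}_qB .$$
Only finitely many terms are nonzero, even when we sum over $o$. Integrating (4.3) over $Y=y$ gives
$$\sum_oJ_o(y)=0.\tag{4.4}$$
For $y<y'$, the difference $J_o(y')-J_o(y)$ is the sum of the residues of the left side of (4.3) at the points of $o$ with $y<Y<y'$. So each $J_o$ is independent of $y$. We may compute it with $y$ near $+\infty$ or near $-\infty$, choosing separately for each orbit.

**Step 4: the poles.** Put $n(u)=\operatorname{ord}_uQ$ and
$$P_1=P+\mathbf 1[2u\in\Lambda],\quad P_2=P,\quad P_3=P+n(-u),\quad P_4=P+n(u)-\mathbf 1[2u+\alpha\in\Lambda].$$
Apart from the two displayed $\vartheta$-factors in each denominator, $B$ has order $P_1(u)-P_2(v)$ and $A$ has order $P_3(u)-P_4(v)$.

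Consider a coset of $L$ in $K$ on which the type of $C$ equals $d$. There each $P_j$ is $0$ for $\nu\ll0$ and is $d$ for $\nu\gg0$. We claim that on this coset
$$P_1,P_3\ge\min(0,d),\qquad P_2,P_4\le\max(0,d).\tag{4.5}$$
This is clear from (4.2) unless the coset contains both some $-t_i$ and some $t_j$. In that case $i=j$, no other index occurs, and $d=0$. Put $m=\nu(u+t_i)$. By (4.1) there are two possibilities.

* If $\nu(2t_i)=0$, then $-P(u)=n(u)=n(-u)=\mathbf 1[2u\in\Lambda]=\mathbf 1[m=0]$.
* If $\nu(2t_i)=1$, then $P=0$ and $n(u)=\mathbf 1[2u+\alpha\in\Lambda]=\mathbf 1[m=0]$.

In both cases (4.5) holds.

An orbit $o$ is determined by $v\bmod L$. The type is invariant under $\mathcal G(L,\eta)$, so it takes the same value $d$ at $u$ and at $v$. If $d=0$, the two orders above are nonnegative by (4.5). If $d>0$, they can be negative only where $\nu(u)$ is bounded above and $\nu(v)$ is bounded below, and there $Y$ is bounded above. If $d<0$, they can likewise be negative only where $Y$ is bounded below. So for $|y|$ large and of suitable sign, only the zeros of the displayed $\vartheta$-denominators contribute to $J_o(y)$.

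**Step 5: the remaining residues.** There are two kinds. If an orbit contains both kinds, they are far apart when $|y|$ is large, and their contributions add.

*Diagonal poles.* These occur in the orbits with $u\equiv v\bmod L$, which correspond to the points $x=v+s/2$ of $G$. Put $q_k=(v+k\alpha,v+k\alpha)$. Then $B$ has a pole at $q_k$, and $A$ has one at $Tq_k$. For $|k|$ large and of the chosen sign,
$$\operatorname{Res}_{q_k}B=\frac{\Phi(q_k)}{\eta-1}=\frac{\eta^{e(x)}F(x,\eta)F(s-x,\eta)}{\eta-1}.$$
The integer $e(x)$ is independent of $k$, because $P(v+k\alpha)$ is eventually constant. Taking residues in (4.3) at $q_k$ shows that $\operatorname{Res}_{Tq_k}A$ is the same number. Its coefficient in $J_o(y)$ is the number of $k$ with $y-1<Y(q_k)<y-r$. This number is $1$, since the $Y(q_k)$ form a progression of step $1-r$.

*Antidiagonal poles.* These occur in the orbits with $u\equiv-v\bmod L$, which correspond to the points $z=v+s/2$ of $X$ with $z+\eta z=s$. Put $q'_k=(-v-k\alpha,v+k\alpha)$. For $|k|$ large,
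$$\operatorname{Res}_{q_k'}B=-\operatorname{Res}_{q_k'}A=\frac{\Phi(q'_k)}{\eta+1}.$$
The $Y(q_k')$ form a progression of step $-(1+r)$, so exactly one of them lies in $(y-r,y+1)$. The contribution is $-\Phi(q'_k)/(\eta+1)$ for that $k$.

It remains to identify $\Phi(q_k')$. Return to the coordinate $z$. The point $q_k'$ is given by $z_0$ and $g$ with $gz_0=\iota z_0$. Since $w$ is even, $\Phi(q_k')$ is the value at $z_0$ of $c_g(z)c_{\iota g\iota}(\iota z)$. The element $\iota g\iota g$ fixes $z_0$, has linear part $\eta^2$, and has cocycle $c_g(z)c_{\iota g\iota}(gz)$. The values of these two functions at $z_0$ differ by a power of $-\eta$. Hence $\Phi(q_k')=\pm\eta^{e'}F(z_0,\eta^2)$.

Substituting both kinds of contribution in (4.4) gives (ii). ∎

## 5. The Frobenius congruence

Let $p$ be an odd prime unramified in $K$, and let $\mathfrak p\mid p$ have degree one. In this section $\|\cdot\|$ is **any** non-archimedean absolute value on $\mathbb C$ inducing $\mathfrak p$ on $K$. Its residue field $k$ is algebraically closed of characteristic $p$. For $\xi,\xi'\in\mathbb C^\times$, write $\xi\sim\xi'$ if $\|\xi/\xi'-1\|<1$. Note that $\xi^p\sim1$ implies $\xi\sim1$.

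Call $\eta$ *regular* if $\mathfrak p$ divides $\eta-1$ and no other prime above $p$ does. Then the $p$-part of $X[\eta-1]$ is cyclic. Let $y$ be a generator of its subgroup $\mathfrak p^{-1}L/L$ of order $p$.

**Lemma 5.1.** *Let $\eta$ be regular. Let $c$ be a factor of level $(L,\eta)$ and quadratic type, with $\|F(z,\eta^2)\|\le1$ for all $z\in X[\eta^2-1]$. For each $x\in X[\eta-1]$, the reduction of $j\mapsto F(x+jy,\eta)$ is a polynomial function $\mathbb F_p\to k$ of degree at most $(p-1)/2$.*

*Proof.* Let $G=X[\eta-1]$. Since $F(x,\eta)^2=F(x,\eta^2)$, the function $F(\cdot,\eta)$ reduces to an element $\bar F$ of the group algebra $k[G]$. In $k$ we have $\eta=1$, $\eta+1\ne0$ and $|G|=0$. So in either case Theorem 4.1 says that the coefficient of $s$ in $\bar F^2$ vanishes. Thus $\bar F^2=0$.

Let $p^e$ be the order of the $p$-part of $G$. The algebra $k[G]$ is a product of copies of $k[t]/(t^{p^e})$, in which $[y]-[0]=t^{p^{e-1}}$. So $\bar F$ is divisible by $t^{(p^e+1)/2}$, and it is killed by $([y]-[0])^{(p+1)/2}$. Newton's interpolation formula finishes the proof. ∎

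### 5.1. Absolute values

For a factor $c$ and $x\in X$, put
$$\mathcal L_c(x)=n^{-1}\log\|F(x,\varepsilon_0^n)\|$$
for any sufficiently divisible $n$. By Proposition 2.2(a), this function depends only on the type $D$, up to an additive constant. By (2.1), the norm corresponds to summing $\mathcal L_c$ over cosets of $L'/L$.

Suppose that $D$ is balanced and that $L'/L$ contains its support. Then the norm has type $0$. So $\mathcal L_c$ has the same mean on all cosets of $L'/L$, and this mean is independent of $L'$. Subtract the mean and call the result $\mathcal L_D$.

The map $D\mapsto\mathcal L_D$ is additive. It commutes with translations, with multiplication by $\beta$ when $\rho(\beta)>0$, and with push-forward. Every $D$ of degree zero has a balanced positive multiple, so the map extends uniquely to such $D$. Define $f_L(x)=\mathcal L_{[-x]-[0]}(0)$. Then $f_L(0)=0$, and:
$$\mathcal L_D(x)=\sum_tD(t)f_L(x-t),\qquad f_{\beta L}(\beta x)=f_L(x)\quad(\rho(\beta)>0),\tag{5.1}$$
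$$f_{L'}(x)-f_{L'}(x')=\sum_{t\in L'/L}\bigl(f_L(x+t)-f_L(x'+t)\bigr).\tag{5.2}$$

**Proposition 5.2.** *If $\eta$ is regular, then $f_L=0$ on $X_L[\eta^2-1]$ for every $L$.*

*Proof.* Let $\Omega\ge0$ be the maximum of $f_L(u)-f_L(u+v)$ over all $L$, all $u\in X_L[\eta^2-1]$ and all $v\in X_L[\eta+1]$. It exists by (5.1) and the finiteness of the class group. By symmetry, all these differences lie in $[-\Omega,\Omega]$.

Suppose that $\Omega>0$, and that it is attained at $(L,u,v)$. Write $f=f_L$. The type
$$D=[-u]+[-\eta u]-[-u-v]-[-\eta u+v]$$
is quadratic and $\eta$-invariant. For $z\in X[\eta^2-1]$,
$$\mathcal L_D(z)=\bigl(f(z+u)-f(z+u+v)\bigr)+\bigl(f(z+\eta u)-f(z+\eta u-v)\bigr)\le2\Omega.$$
For $z\in X[\eta-1]$ the two brackets are equal, because $f$ is $\eta$-invariant. In particular $\mathcal L_D(0)=2\Omega$.

Take a factor of level $(L,\eta)$ and type $D$, and multiply it by a constant factor so that $F(0,\eta)=1$. Then $\mathcal L_c=\mathcal L_D-2\Omega$, so Lemma 5.1 applies. The polynomial it gives at $x=0$ is nonzero, so it has at most $(p-1)/2$ zeros. Therefore
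$$d(j):=f(u+jy)-f(u+v+jy)$$
equals $\Omega$ for at least $(p+1)/2$ values of $j\in\mathbb F_p$.

If $d(j_0)=-\Omega$ for some $j_0$, the same argument applied to $(L,u+v+j_0y,-v)$ gives $d(j)=-\Omega$ for at least $(p+1)/2$ values of $j$. This is impossible. Hence $d(j)>-\Omega$ for all $j$, and
$$\sum_jd(j)>\frac{p+1}2\,\Omega-\frac{p-1}2\,\Omega=\Omega.$$
By (5.2), the sum equals $f_{\mathfrak p^{-1}L}(u)-f_{\mathfrak p^{-1}L}(u+v)$, which is at most $\Omega$. This contradiction shows that $\Omega=0$.

Now apply (5.2) with $L'=(1+\eta)^{-1}L$ and $x'=0$, and use (5.1). For $u\in X[\eta^2-1]$ we obtain
$$f_L((1+\eta)u)=\mathrm N(1+\eta)\,f_L(u).$$
If $\mathrm N(1+\eta)>1$, choosing $u$ with $|f_L(u)|$ maximal proves the claim. In general, first replace $\eta$ by $\eta^{p^i}$. This unit is again regular, and $\mathrm N(1+\eta^{p^i})\to\infty$. ∎

### 5.2. Congruences

Let $\tau$ be the shift $x\mapsto x+y$, acting on functions, and put $\Delta=\tau-1$. It acts additively on types and multiplicatively on values. Thus $\Delta F(x)=F(x+y)/F(x)$.

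**Lemma 5.3.** *If $\eta$ is regular and $c$ has level $(L,\eta)$ and type $\Delta^2[0]$, then $\Delta F(x,\eta)\sim1$ for all $x\in X[\eta-1]$.*

*Proof.* Normalize so that $F(0,\eta)=1$. By Proposition 5.2 and (5.1), $\|F(z,\eta^2)\|=1$ on $X[\eta^2-1]$. Both $c$ and $c^{-1}$ have quadratic type. By Lemma 5.1, the reductions of $F(x+jy,\eta)$ and of its inverse are polynomials in $j$ of degree at most $(p-1)/2$. Their product has degree less than $p$ and equals $1$ on $\mathbb F_p$, so it is the constant polynomial $1$. Both polynomials are therefore constant. ∎

**Proposition 5.4.** *Let $\mathfrak a$ be prime to $6$, and put $m=|(\mathcal O/\mathfrak a)^\times|$. If $\eta\equiv1\bmod\mathfrak p$ and $\eta^m$ is regular, then*
$$E_{\mathfrak a}(x+y,\eta;L)\sim E_{\mathfrak a}(x,\eta;L)\qquad\text{for all }x\in X[\eta-1].$$

*Proof.* Write $E=E_{\mathfrak a}(\cdot,\eta;L)$. Let $c$ have level $(L,\eta)$ and type $\Delta^2[0]$. Take its norm to $\mathfrak a^{-1}L$, restrict back to $L$, and divide by $c^{\mathrm N\mathfrak a}$. The resulting factor has type $\Delta^2D_{\mathfrak a}$. By (2.1), its values on $X[\eta-1]$ are
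$$F^{\mathfrak a}(x)=F(x,\eta)^{-\mathrm N\mathfrak a}\prod_oF(x+t_o,\eta^{|o|}),$$
where $o$ runs over the $\eta$-orbits in $\mathfrak a^{-1}L/L$ and $t_o\in o$. Each $|o|$ divides $m$, so each $\eta^{|o|}$ is regular. Lemma 5.3 gives $\Delta F^{\mathfrak a}\sim1$.

The function $\Delta^2E$ also consists of the values of a factor of type $\Delta^2D_{\mathfrak a}$. By Proposition 2.2(a), $\Delta^2E/F^{\mathfrak a}$ is a constant times a character $\chi$. Since $\chi(y)^p=1$, we obtain $\Delta^3E\sim1$.

In $\mathbb Z[\tau]/(\tau^p-1)$, the element $p\Delta$ is a multiple of $\Delta^3$, because $(\zeta_p-1)^2$ divides $p$ in $\mathbb Z[\zeta_p]$. Hence $(\Delta E)^p\sim1$, and so $\Delta E\sim1$. ∎

**Theorem 5.5.** *Fix $\mathfrak a$ prime to $6$ and a positive power $\varepsilon$ of $\varepsilon_0$. Consider the primes $p=\mathfrak p\mathfrak q$ with $\mathfrak p$ of degree one and $\mathfrak q$ of degree two. For all but finitely many of them,*
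$$E_{\mathfrak a}(x,\varepsilon;\mathfrak p^{-1}L)\sim E_{\mathfrak a}(x,\varepsilon;L)^p$$
*for every $\|\cdot\|$ above $\mathfrak p$, every $L$, and every $x\in X_L[\varepsilon-1]$.*

*Proof.* With $m$ as above, exclude the primes dividing $2\mathrm N\mathfrak a$ or the discriminant of the minimal polynomial of $\varepsilon^m$. Let $n\mid p-1$ be the order of $\varepsilon$ modulo $\mathfrak p$.

If $\varepsilon^{nm}\equiv1\bmod\mathfrak q$, then $\varepsilon^m\bmod\mathfrak q$ lies in $\mathbb F_p$. The minimal polynomial of $\varepsilon^m$ would then have a repeated root modulo $p$, which we have excluded. So Proposition 5.4 applies to $\eta=\varepsilon^n$.

The $\varepsilon$-orbits in $x+\mathfrak p^{-1}L/L$ are $\{x\}$ and $(p-1)/n$ orbits of size $n$. Each of the latter contributes to Proposition 3.2(c) a factor
$$E_{\mathfrak a}(x+jy,\varepsilon^n;L)\sim E_{\mathfrak a}(x,\varepsilon^n;L)=E_{\mathfrak a}(x,\varepsilon;L)^n.$$
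Multiplying over all orbits gives the result. ∎

## 6. Proof of Theorem A

Let $\mathfrak a$ be prime to $6$, and let $\mathfrak f\ne\mathcal O$ be prime to $\mathfrak a$. For $\mathfrak b$ integral and prime to $\mathfrak f$, put
$$u_{\m,}\!$$

wait

$$u_{\mathfrak f}(\mathfrak b)=E_{\mathfrak a}(1,\varepsilon_{\mathfrak f};\mathfrak f\mathfrak b^{-1}).$$
By Proposition 3.2(a), this depends only on the narrow ray class of $\mathfrak b$. By Proposition 3.3, it suffices to prove the assertions of Theorem A for these numbers. Theorem 5.5 reads
$$u_{\mathfrak f}(\mathfrak b\mathfrak p)\sim u_{\mathfrak f}(\mathfrak b)^p.\tag{6.1}$$

**Algebraicity.** The Galois closure $\tilde K$ of $K$ has group $S_3$, so there are infinitely many primes $p=\mathfrak p\mathfrak q$. Fix one that is prime to $\mathfrak f$ and satisfies (6.1). Let $d$ be the order of $\mathfrak p$ in the narrow ray class group. Then $u_{\mathfrak f}(\mathfrak b)^{p^d-1}\sim1$. Hence $\|u_{\mathfrak f}(\mathfrak b)\|=1$ for every absolute value on $\mathbb C$ above $\mathfrak p$.

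For a transcendental number $\xi$, the $\mathfrak p$-adic absolute value extends to $K(\xi)$ by a Gauss norm with $\|\xi\|=2$, and from there to $\mathbb C$. So $u_{\mathfrak f}(\mathfrak b)$ is algebraic.

**Reciprocity.** Let $M\subset\mathbb C$ be a finite Galois extension of $\mathbb Q$ containing $K(\mathfrak f)$ and all $u_{\mathfrak f}(\mathfrak b)$. Let $\sigma\in\mathrm{Gal}(M/K)$ be nontrivial on $\tilde K$, and write $\sigma|_{K(\mathfrak f)}=\sigma_{\mathfrak c}$.

By Chebotarev's theorem, infinitely many primes $\mathfrak P$ of $M$ have Frobenius $\sigma$ over $\mathbb Q$. For each of them, the prime below factors in $K$ as $p=\mathfrak p\mathfrak q$, where $\mathfrak p=\mathfrak P\cap K$ has degree one and lies in the class of $\mathfrak c$. Extend the $\mathfrak P$-adic absolute value to $\mathbb C$. For all but finitely many such $\mathfrak P$, (6.1) gives
$$\sigma u_{\mathfrak f}(\mathfrak b)\equiv u_{\mathfrak f}(\mathfrak b)^p\equiv u_{\mathfrak f}(\mathfrak b\mathfrak c)\pmod{\mathfrak P}.$$
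Therefore $\sigma u_{\mathfrak f}(\mathfrak b)=u_{\mathfrak f}(\mathfrak b\mathfrak c)$.

The elements $\sigma$ just considered form the complement of a subgroup of index two, so they generate $\mathrm{Gal}(M/K)$. The formula thus holds for all $\sigma$. This proves that $u_{\mathfrak f}(\mathfrak b)\in K(\mathfrak f)$, and it proves the reciprocity law.

**The real place.** Complex conjugation at every place above the real place is $\sigma_\infty=\sigma_{(\beta)}$, where $\beta\equiv-1\bmod\mathfrak f$ and $\rho(\beta)>0$. Proposition 3.2(a),(b) give
$$\sigma_\infty u_{\mathfrak f}(\mathfrak b)=u_{\mathfrak f}(\mathfrak b)^{-1}.\tag{6.2}$$
So the absolute value at those places is $1$.

**Units.** We use a norm argument familiar from Euler systems. Put $u=u_{\mathfrak f}(\mathcal O)$, and let $\mathfrak l\nmid\mathfrak a\mathfrak f$ be a prime. Apply Proposition 3.2(c) to $\mathfrak f\mathfrak l\subset\mathfrak f$ and $x=1$.

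The fibre $(1+\mathfrak f)/\mathfrak f\mathfrak l$ is identified with $\mathcal O/\mathfrak l$. Represent its points by elements $\beta$ with $\rho(\beta)>0$, and use Proposition 3.2(a). The point $0$ contributes $\sigma_{\mathfrak l}^{-1}u$. The other orbits are indexed by
$$(\mathcal O/\mathfrak l)^\times/\langle\varepsilon_{\mathfrak f}\rangle=\mathrm{Gal}(K(\mathfrak f\mathfrak l)/K(\mathfrak f)),$$
and they contribute the conjugates of $u_{\mathfrak f\mathfrak l}(\mathcal O)$. Hence
$$u/\sigma_{\mathfrak l}^{-1}u=\mathrm N_{K(\mathfrak f\mathfrak l)/K(\mathfrak f)}\,u_{\mathfrak f\mathfrak l}(\mathcal O).\tag{6.3}$$

Let $\mathfrak r$ be any prime of $K$. Let $\varpi$ generate a positive power of $\mathfrak r$, with $\rho(\varpi)>0$. Let $l$ be a large rational prime. The field $K(\mu_l,\varepsilon_0^{1/l},\varpi^{1/l})$ has degree $l^2$ over $K(\mu_l)$. It is linearly disjoint from $K(\mathfrak f)$ over $K$, because $K(\mu_l)/K$ is totally ramified above $l$ and $l\nmid[K(\mathfrak f):K]$. By Chebotarev's theorem there is a prime $\mathfrak l\nmid\mathfrak a\mathfrak f\mathfrak r$ such that:

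* $\sigma_{\mathfrak l}=\sigma_\infty$ on $K(\mathfrak f)$;
* $\varepsilon_0$ is an $l$-th power modulo $\mathfrak l$, and $\varpi$ is not.

The order of $\mathfrak r$ in the narrow ray class group modulo $\mathfrak l$ is then divisible by $l$. So the primes above $\mathfrak r$ have residue degree divisible by $l$ in $K(\mathfrak f\mathfrak l)/K(\mathfrak f)$. By (6.2) and (6.3), $u^2$ is a norm from this extension. Its valuations at primes above $\mathfrak r$ are therefore divisible by $l$. Since $l$ is arbitrarily large, they vanish. Thus $u$ and its conjugates are units. ∎

## 7. Proofs of Theorem B and Corollary C

**Proof of Theorem B.** If the real place splits in $H$, then two places of $S$ split completely. Since $|S|\ge3$, all $\zeta_S'(0,\sigma)$ vanish, and $u=1$ works.

Otherwise, choose $\mathfrak f$ with $H\subset K(\mathfrak f)$ whose prime divisors are exactly the finite places of $S$. Then $K(\mathfrak f)$ is totally complex. For fixed $S$, Stark's conjecture for an abelian extension implies it for every subextension [T, Proposition IV.3.5]. So we may take $H=K(\mathfrak f)$. The rest follows the argument of Coates and Tate [T, IV.1].

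Let $\mathfrak a,\mathfrak a'$ range over primes of degree one that are prime to $6W\mathrm N\mathfrak f$, and put $v_{\mathfrak a}=\mathbf\Gamma_{\mathfrak a}(\mathfrak f)$. The left side of Proposition 3.2(d) is symmetric in $\mathfrak a$ and $\mathfrak a'$. With Theorem A this gives
$$v_{\mathfrak a}^{\,\sigma_{\mathfrak a'}-\mathrm N\mathfrak a'}=v_{\mathfrak a'}^{\,\sigma_{\mathfrak a}-\mathrm N\mathfrak a}.\tag{7.1}$$

By Chebotarev's theorem, $W$ is the greatest common divisor of the numbers $\mathrm N\mathfrak a-1$ with $\sigma_{\mathfrak a}=1$. Write $W=\sum_ir_i(\mathrm N\mathfrak a_i-1)$ using such primes, and put $u=\prod_iv_{\mathfrak a_i}^{r_i}$. By Theorem A, $u$ is a unit satisfying assertion 2. By reciprocity and (1.2),
$$\log|\sigma_{\mathfrak b}u|^2=\sum_ir_i(1-\mathrm N\mathfrak a_i)\,\zeta_{\mathfrak f}'(\mathfrak b,0)=-W\zeta'_{\mathfrak f}(\mathfrak b,0).$$
This is assertion 1.

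By (7.1), $u^{\sigma_{\mathfrak a}-\mathrm N\mathfrak a}=v_{\mathfrak a}^{-W}$. Let $\xi^W=u$. Let $g,g'\in\mathrm{Gal}(\overline K/K)$ restrict to $\sigma_{\mathfrak a},\sigma_{\mathfrak a'}$ on $H$, and put $N=\mathrm N\mathfrak a$ and $N'=\mathrm N\mathfrak a'$. Then
$$g\xi=\zeta\,\xi^Nv_{\mathfrak a}^{-1},\qquad g'\xi=\zeta'\xi^{N'}v_{\mathfrak a'}^{-1}$$
for some $\zeta,\zeta'\in\mu_W$. In particular $H(\xi)/K$ is Galois. Moreover,
$$gg'\xi=\zeta^{N'}\zeta'^{N}\,\xi^{NN'}\,\bigl(v_{\mathfrak a}^{N'}\cdot\sigma_{\mathfrak a}v_{\mathfrak a'}\bigr)^{-1}.$$
By (7.1) the right side is symmetric in $g$ and $g'$. So $H(\xi)/K$ is abelian, which is assertion 3. ∎

**Proof of Corollary C.** Suppose that $g\in\mathrm{Gal}(K^{\mathrm{ab}}/K)$ fixes all the numbers $\mathbf\Gamma_{\mathfrak a}(\mathfrak f\mathfrak b^{-1})$. Let $\chi$ be a character of $\mathrm{Gal}(K^{\mathrm{ab}}/K)$ with $\chi(\sigma_\infty)=-1$, and let $\mathfrak f$ be the finite part of its conductor. Then $K(\mathfrak f)$ is totally complex. By the functional equation, $L(s,\chi)$ has a simple zero at $s=0$. Summing (1.2) over narrow ray classes gives
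$$\sum_{\mathfrak b}\chi(\mathfrak b)\log|\sigma_{\mathfrak b}\mathbf\Gamma_{\mathfrak a}(\mathfrak f)|^2=\bigl(\chi(\mathfrak a)^{-1}-\mathrm N\mathfrak a\bigr)L'(0,\chi)\ne0.$$
Replacing $\sigma_{\mathfrak b}$ by $g\sigma_{\mathfrak b}$ in the sum shows that $\chi(g)=1$. Characters with $\chi(\sigma_\infty)=-1$ exist, for example the character of $K(i)/K$, so they generate the whole character group. Hence $g=1$. ∎
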